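\documentclass[10pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fd}{\mathfrak{d}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\hol}{hol}

\newtheorem{Def}{Definition}[section]
\newtheorem{Ex}[Def]{Example}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lem}[Def]{Lemma}

\title{\bf The isomorphism problem for\\ virtually solvable groups of finite rank}
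\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
D.~Segal proved in 1990 that the isomorphism problem for virtually polycyclic groups is decidable. We extend this to all finitely presented virtually solvable groups of finite rank, and to all finitely generated virtually solvable groups of matrices over a number field. Translation-like actions on nilpotent groups are used to turn isomorphisms into rational points on finitely many cosets of linear algebraic groups. These points are subject to $p$-adic conditions which are open but in general not compact, and we give an algorithm that decides whether such conditions can be met.
\end{abstract}

\section{Introduction}

The isomorphism problem is decidable for finitely generated nilpotent groups by the work of F.~Grunewald and D.~Segal \cite{gs80}, and for virtually polycyclic groups by the work of Segal \cite{sega90}. It is undecidable for finitely presented solvable groups in general \cite{bgs86}. The classical class between these two consists of the virtually solvable groups of finite rank. Here a group has finite (Pr\"ufer) rank if, for some $r$, each of its finitely generated subgroups can be generated by $r$ elements. Examples are the solvable Baumslag--Solitar groups, all ascending HNN extensions of polycyclic groups, and all finitely generated solvable subgroups of $\GL(n,\Q)$.

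The word, membership and conjugacy problems for this class were treated by V.~Kopytov, F.~Cannonito and D.~Robinson \cite{kopy68,cr84,robi86}, and further algorithms are given in \cite{dfo13}. To our knowledge the isomorphism problem has remained open. Our first result solves it.

\begin{Thm}\label{mainfp}
There is an algorithm which, given finite presentations of two virtually solvable groups of finite rank, decides whether the groups are isomorphic.
\end{Thm}

\noindent The groups need not be residually finite, so the theorem includes the non-Hopfian examples of H.~Abels \cite{abel79}. On the other hand, many groups of finite rank have no finite presentation, for example $\Z[\frac16]\rtimes\Z$ with the generator acting by $\frac23$. The second result covers such groups when they are given by matrices.

\begin{Thm}\label{mainlin}
There is an algorithm which, given two finite sets of invertible matrices over a number field, each generating a virtually solvable group, decides whether these two groups are isomorphic.
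\end{Thm}

\noindent By the Tits alternative, the hypothesis only excludes groups with a non-abelian free subgroup. It cannot be dropped, since isomorphism is undecidable for finitely generated subgroups of $\GL(4,\Z)$ \cite{mill71}. Apart from \cite{sega90}, the closest earlier results we know are the algorithms of Grunewald and Segal for $S$-arithmetic groups \cite{gs85}, and the decidability of shift equivalence due to K.~Kim and F.~Roush \cite{kr88}. The latter concerns the modules which underlie ascending HNN extensions of $\Z^n$. We make no claims about running times.

The starting point is a theorem of J.~Der\'e \cite{dere18}: a virtually polycyclic group has a translation-like action on a nilpotent Lie group, and morphisms are induced by affine maps between such actions. For groups of finite rank the corresponding actions are no longer properly discontinuous, but the argument for isomorphisms still works. Up to inner automorphisms, all isomorphisms between two matrix groups then lie on finitely many cosets of linear algebraic groups.

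For polycyclic groups one is left with an orbit problem for an arithmetic group. In our situation the relevant groups are neither arithmetic nor $S$-arithmetic, see Example \ref{gauss}. They are cut out by open subgroups of $p$-adic groups which are neither compact nor of finite index. Theorem \ref{cosets} handles all such conditions and is the main new tool. To pass from matrix groups to Theorem \ref{mainfp}, we lift isomorphisms to linear quotients of a free group and use the covering theorem of P.~Kropholler and K.~Lorensen \cite{kl20}.

Section \ref{prel} collects the results that we quote. Translation-like actions are the subject of Section \ref{sec:trans}, and Section \ref{sec:local} describes unipotent normal subgroups by $p$-adic conditions. The arithmetic algorithm is given in Section \ref{sec:cosets}. We prove Theorem \ref{mainlin} in Section \ref{sec:lin} and Theorem \ref{mainfp} in Section \ref{sec:fp}.

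\section{Preliminaries}\label{prel}

We recall the necessary facts on groups of finite rank, on linear groups and on algorithms.

\paragraph{Groups of finite rank}

The \textbf{Hirsch length} $h(\Gamma)$ of a virtually solvable group of finite rank is the sum of the torsion-free ranks of the factors in a subnormal series with abelian or finite factors. It is additive in extensions and vanishes exactly for torsion groups. We write $\Fitt(\Gamma)$ for the product of the nilpotent normal subgroups, and $\Gamma(\ell)$ for the intersection of the subgroups of index at most $\ell$. The following facts can be found in \cite[Chapters 5 and 10]{lr04}.

\begin{Thm}\label{structure}
Let $\Gamma$ be a finitely generated virtually solvable group. Then $\Gamma$ has finite rank if and only if it is minimax. In that case $R=\bigcap_\ell\Gamma(\ell)$ is a direct product of finitely many quasicyclic groups, and $\Gamma/R$ is virtually torsion-free and embeds in some $\GL(n,\Q)$. Moreover, $\Fitt(\Gamma)$ is nilpotent and $\Gamma/\Fitt(\Gamma)$ is virtually abelian.
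\end{Thm}

The next statement is part of the main theorem of \cite{kl20}. It is needed only in Section \ref{sec:fp}.

\begin{Thm}\label{cover}
For every finitely generated virtually solvable minimax group $\Gamma$, there is an epimorphism $\psi:\Gamma^*\to\Gamma$ from a finitely generated, virtually torsion-free, virtually solvable minimax group such that $\psi^{-1}(\Fitt(\Gamma))$ is nilpotent.
\end{Thm}

We also use two theorems of P.~Hall, see \cite{lr04}. Finitely generated virtually metabelian groups are residually finite. If $P$ is a nilpotent normal subgroup of a group $K$ and $K/[P,P]$ is nilpotent, then $K$ is nilpotent.

\paragraph{Linear groups}

A bar denotes the Zariski closure, and $U(H)$ is the unipotent radical of a linear algebraic group $H$. If $H$ is defined over a field $k$ of characteristic $0$, then $H=U(H)\rtimes L$ for a reductive $k$-subgroup $L$. This \textbf{Levi subgroup} is unique up to conjugation by $k$-points of $U(H)$ \cite[Chapter VIII]{hoch81}. If $H$ is virtually solvable, then $L$ is virtually a torus, and all its elements are semisimple.

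In this paper a \textbf{matrix group} always means a finitely generated virtually solvable subgroup $\Gamma$ of some $\GL(n,\Q)$, given by generators. Its \textbf{enveloping algebra} $\cA$ is its linear span over $\Q$. With $\cJ$ the radical of $\cA$, we put
$$\Lambda=\Gamma\cap(1+\cJ)=\Gamma\cap U(\overline\Gamma),\qquad \Phi=\Gamma/\Lambda\le(\cA/\cJ)^\times .$$
The group $\Phi$ is a completely reducible matrix group and hence virtually abelian.

Let $M$ be any group of unipotent rational matrices. Then $\dim\overline M=h(M)$, and $M$ has a finitely generated Zariski-dense subgroup. We write $M_p$ for the $p$-adic closure of $M$ in $\overline M(\Q_p)$. If $M$ is finitely generated, it has a \textbf{Mal'cev basis} $\mu_1,\dots,\mu_f$. The map $(t_1,\dots,t_f)\mapsto\mu_1^{t_1}\cdots\mu_f^{t_f}$ is then a $\Q$-isomorphism of varieties from affine space onto $\overline M$. It maps $\Z^f$ onto $M$ and $\Z_p^f$ onto $M_p$, and $M_p$ is the pro-$p$ completion of $M$, see \cite{sega83}. It follows that $M_p$ is open in $\overline M(\Q_p)$ for every $M$, finitely generated or not.

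For a finite set $S$ of primes, let $\Z_S=\Z[1/p:p\in S]$ and $\Q_S=\prod_{p\in S}\Q_p$. For a $\Q$-group $\bG\le\GL(d,\C)$ put $\bG(\Z_S)=\bG\cap\GL(d,\Z_S)$. We need the following three theorems.
\begin{enumerate}[(L1)]
\item The set $\bG(\Z_S)\backslash\bG(\Q_S)/K$ is finite for every compact open subgroup $K$. This is Borel's finiteness of class numbers \cite{bore63}.
\item If $\bG$ is unipotent, then $\bG(\Z_S)$ is dense in $\bG(\Q_S)$ \cite[Section 7.1]{pr94}.
\item If $L$ is a reductive $\Q_p$-group, then $L(\Q_p)=CYC$ for a compact set $C$, where $Y$ is the group of values at $p$ of the cocharacters of a maximal split torus. This follows from the Cartan decomposition of the identity component \cite[Section 3.3]{tits79}.
\end{enumerate}

\paragraph{Algorithms}

Besides linear algebra over $\Z$ and $\Q$, elimination theory and the computation of presentations for finitely generated unipotent groups, we use the following algorithms.
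\begin{enumerate}[({A}1)]
\item The first-order theory of the valued field $\Q_p$ is decidable, uniformly in $p$ (Ax--Kochen and Ershov, see \cite{ak65}). We call a subset of $\Q_p^n$ \textbf{definable} if we can write down a first-order formula for it.
\item Given a principal congruence subgroup of $\GL(d,\Z)$, an algebraic representation of $\GL_d$ over $\Q$ and two rational vectors, one can decide whether the vectors lie in the same orbit of the subgroup \cite[Part I, Algorithm A]{gs80}.
\item The lattice of multiplicative relations between commuting invertible rational matrices is computable \cite{bbcil96}.
\item The Zariski closure of a finitely generated subgroup of $\GL(n,\Q)$ is computable \cite{djk05}.
\end{enumerate}
We often find an object \textbf{by enumeration}. This means that the object is known to exist, and that we run through all candidates together with all finite verifications of the required property.

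\begin{Lem}\label{top}
For a matrix group $\Gamma$, one can compute a finite presentation of $\Phi$ on the given generators and a basis of a free abelian normal subgroup of finite index, and one can decide membership in $\Phi$. In particular, $\Lambda$ is the normal closure in $\Gamma$ of a computable finite set.
\end{Lem}

\begin{proof}
By enumeration we find commuting elements of $\Phi$ which generate a normal subgroup $P$ of finite index, together with a finite set meeting every coset. Indeed, these properties are witnessed by finitely many equalities between words. By (A3) we get a presentation of $P$ and a membership test for $P$. These give the multiplication table of $\Phi/P$, and hence a presentation and a membership test for $\Phi$. A suitable power of $P$ is free abelian.
\end{proof}

\section{Translation-like actions of groups of finite rank}\label{sec:trans}

In this section $\Gamma$ is a finitely generated virtually solvable group of finite rank. We construct representations of $\Gamma$ in which every isomorphism becomes a conjugation. An arbitrary faithful representation does not have this property, as the subgroups $\langle2\rangle$ and $\langle3\rangle$ of $\GL(1,\Q)$ show. The arguments are adapted from \cite[Sections 4--6]{dere18}, where the use of the graph of a morphism is attributed to \cite{ragh72}. Algebraic hulls of virtually torsion-free minimax groups are known as well, see \cite{dv26}. We include the proofs because we need an effective version which allows torsion.

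\begin{Lem}\label{inequality}
Every matrix group $\Gamma$ satisfies $\dim U(\overline\Gamma)\le h(\Gamma)$.
\end{Lem}

\begin{proof}
The virtually abelian group $\Phi$ is Zariski-dense in $\overline\Gamma/\overline\Lambda$. So the identity component of this quotient is the product of a torus and a vector group, and the vector group is spanned by $h(\Phi)$ elements. Since $\dim\overline\Lambda=h(\Lambda)$, the lemma follows.
\end{proof}

\begin{Def}
A representation $\sigma:\Gamma\to\GL(n,\Q)$ is \textbf{full} if the unipotent radical $N$ of $H=\overline{\sigma(\Gamma)}$ has dimension $h(\Gamma)$. Given a full representation and a Levi subgroup $L\le H$ defined over $\Q$, we call the action
$$\rho:\Gamma\to\Aff(N)=N\rtimes\Aut(N)$$
of $\Gamma$ on $H/L=N$ a \textbf{translation-like action}.
\end{Def}

\noindent If $\sigma(\gamma)=nl$ with $n\in N(\Q)$ and $l\in L(\Q)$, then $\rho(\gamma)(x)=nlxl^{-1}$. Two linear representations are attached to $\rho$. The first is the \textbf{holonomy} $\hol(\gamma)=\Ad(l)$ on the rational Lie algebra $\fn$ of $N$. It is completely reducible, since its image is Zariski-dense in $\Ad(L)$.

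For the second, let $\cU(N)$ be the quotient of the universal enveloping algebra of $\fn$ by the $(c+1)$-th power of its augmentation ideal, where $c$ is the nilpotency class. By Birkhoff's embedding theorem and the exponential map, $N(\Q)$ embeds as a spanning subset of this finite-dimensional algebra. A rational \textbf{affine isomorphism} $N_1\to N_2$ is a map $n\mapsto\delta(n)x$, with $\delta$ a $\Q$-isomorphism and $x\in N_2(\Q)$. It extends uniquely to a linear isomorphism $\cU(N_1)\to\cU(N_2)$. Hence $\rho$ defines a representation $\hat\rho$ on $\cU(N)$ with the same kernel, in which translations act unipotently.

\begin{Prop}\label{exist}
From a representation $\Gamma\to\GL(n,\Q)$ with torsion kernel, one can compute a translation-like action of $\Gamma$. For every translation-like action $\rho$, the kernel is a torsion group, and nilpotent normal subgroups of $\Gamma$ act by translations.
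\end{Prop}

\begin{proof}
Let $\Lambda$ and $\Phi$ belong to the image of the given representation, and take a normal subgroup $\Z^r\le\Phi$ of finite index. Represent $\Z^r$ by translation matrices of size $r+1$ and induce this representation to $\Phi$. Let $\sigma$ be the sum of the given and the induced representation. The unipotent radical of $H=\overline{\sigma(\Gamma)}$ maps onto an $r$-dimensional group in the second summand, and the kernel contains $\overline\Lambda$. Its dimension is therefore at least $h(\Lambda)+r=h(\Gamma)$, so $\sigma$ is full by Lemma \ref{inequality}.

We compute $H$ by (A4), and $N$ by intersecting $H$ with $1$ plus the radical of the enveloping algebra. By enumeration we find $n_j\in N(\Q)$, one for each generator $\gamma_j$, such that the elements $n_j^{-1}\sigma(\gamma_j)$ generate a semisimple algebra. The group generated by these elements has a reductive Zariski closure $L$ with $NL=H$. So $L$ is a Levi subgroup, and we know $\rho$ on the generators.

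The closure of $\hat\rho(\Gamma)$ has unipotent radical $N$. Thus $h(\hat\rho(\Gamma))\ge h(\Gamma)$ by Lemma \ref{inequality}, and the kernel is torsion. Finally, let $\sigma(\gamma)=nl$ with $\gamma$ in a nilpotent normal subgroup. The closure of the image of this subgroup is nilpotent and normal in $H$, so $\Ad(\sigma(\gamma))$ is unipotent on $\fn$. As $n$ acts trivially on the factors of the lower central series, $\Ad(l)$ is unipotent too. It is also semisimple, and hence trivial.
\end{proof}

\begin{Thm}\label{affine}
Let $\rho_i:\Gamma_i\to\Aff(N_i)$ be translation-like actions, for $i\in\{1,2\}$. For every isomorphism $\varphi:\Gamma_1\to\Gamma_2$ there is a rational affine isomorphism $\alpha:N_1\to N_2$ with
$$\rho_2(\varphi(\gamma))\circ\alpha=\alpha\circ\rho_1(\gamma)$$
for all $\gamma\in\Gamma_1$. In particular, $\hat\rho_2\circ\varphi$ is equivalent over $\Q$ to $\hat\rho_1$, and $\hol_2\circ\varphi$ to $\hol_1$.
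\end{Thm}

\begin{proof}
Let $\sigma_i$ and $H_i=N_i\rtimes L_i$ define $\rho_i$, and let $H$ be the Zariski closure of
$$\{(\sigma_1(\gamma),\sigma_2(\varphi(\gamma)))\mid\gamma\in\Gamma_1\}.$$
The projections $p_i:H\to H_i$ are onto, so they map $U(H)$ onto $N_i$. By Lemma \ref{inequality} we have $\dim U(H)\le h(\Gamma_1)=\dim N_i$. Hence both maps $U(H)\to N_i$ are isomorphisms.

Take a Levi subgroup $L\le H$ over $\Q$. Then $p_i(L)=x_iL_ix_i^{-1}$ for some $x_i\in N_i(\Q)$. The equivariant map $H/L\to H_i/L_i$ sending $gL$ to $p_i(g)x_iL_i$ is the affine isomorphism $\alpha_i:U(H)\to N_i$ given by $u\mapsto p_i(u)x_i$. We take $\alpha=\alpha_2\circ\alpha_1^{-1}$. Its linear extension intertwines the $\hat\rho_i$. Writing $\alpha$ as a group isomorphism followed by a left translation, we see that this group isomorphism intertwines the holonomies.
\end{proof}

For completely reducible groups, such as the image of the holonomy, there are few linear isomorphisms. In the polycyclic case a finiteness statement of this kind is used in \cite{bg06}.

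\begin{Lem}\label{list}
Given completely reducible matrix groups $\Phi$ and $\Phi'$, one can compute a finite list of isomorphisms $\Phi\to\Phi'$ which contains, up to inner automorphisms of $\Phi'$, every isomorphism that extends to an isomorphism of the enveloping algebras.
\end{Lem}

\begin{proof}
By Lemma \ref{top} we can choose $\ell$ such that $P=\Phi(\ell)$ and $P'=\Phi'(\ell)$ are abelian, and compute these subgroups. By Clifford's theorem their enveloping algebras are semisimple, so they are products of number fields. There are finitely many isomorphisms between these algebras, and we can list those which map $P$ onto $P'$. We can also list the isomorphisms $\Phi/P\to\Phi'/P'$.

Fix one member of each list, and choose transversals $t_j$ and $t_j'$ which correspond to each other. An isomorphism which induces the two fixed maps is given by $t_j\mapsto x_jt_j'$ with $x_j\in P'$. Compatibility with the conjugation action on $P$ does not depend on the $x_j$. The remaining conditions, which come from the products $t_it_j$, form an inhomogeneous linear system over $P'$. If this system is solvable, its solutions modulo conjugation by $P'$ are in bijection with the finite group $H^1(\Phi/P,P')$. Representatives are found by linear algebra over $\Z$.
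\end{proof}

\section{Local description of unipotent subgroups}\label{sec:local}

The unipotent part $\Lambda$ of a matrix group is usually not finitely generated. We show that it is nevertheless determined by finitely many definable $p$-adic conditions. The following example shows what has to be expected.

\begin{Ex}\label{gauss}
Let $\Lambda=\Z[i][\frac1{2+i}]$ and $\Gamma=\Lambda\rtimes\Z$, where the generator acts as multiplication by $2+i$. In $\Q(i)\otimes\Q_5=\Q_5\times\Q_5$ we have $\Lambda_5=\Q_5\times\Z_5$, and the line $\Q_5\times0$ is not defined over $\Q$. The module automorphisms of $\Lambda$ form the group $\langle i,2+i\rangle$ of rank $1$. It lies between the finite group $\Z[i]^\times$ and the group $\Z[i][\frac15]^\times$ of rank $2$.
\end{Ex}

\begin{Lem}\label{closed}
Let $C$ be a closed subgroup of $\bU(\Q_p)$, with $\bU$ a unipotent $\Q_p$-group of dimension $m$. Then $C$ has a normal subgroup $\exp(\fd)$ with compact quotient, where $\fd$ is a Lie subalgebra, and
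\begin{equation}\label{form}
C=\exp(\fd)\exp(\Z_pv_1)\cdots\exp(\Z_pv_m)
\end{equation}
for some vectors $v_j$, which may be zero.
\end{Lem}

\begin{proof}
We use induction on $m$ and may assume that $C$ is Zariski-dense. Suppose first that $C$ is compact, and take a central series $\bU_j$ with one-dimensional factors. The image of $C\cap\bU_j$ in $\bU_j/\bU_{j+1}$ is a compact subgroup of $\Q_p$, so it is topologically generated by the image of one element $\exp(v_j)\in C\cap\bU_j$. This gives \eqref{form} with $\fd=0$.

Otherwise there are $c_k\in C$ and integers $n_k\to\infty$ such that $p^{n_k}\log c_k$ converges to some $v\ne0$. For $t\in\Q_p$ we have $tp^{n_k}\in\Z_p$ for large $k$, and therefore $\exp(tv)\in C$. Let $v$ lie in the $j$-th term of the upper central series, with $j$ minimal. Since $\log C$ spans the Lie algebra, there are $g_1,\dots,g_{j-1}\in C$ for which the central element $w=[v,\log g_1,\dots,\log g_{j-1}]$ is non-zero. The group commutator $[\exp(tv),g_1,\dots,g_{j-1}]$ equals $\exp(tw)$. So $C$ contains the central subgroup $\exp(\Q_pw)$, and we apply the induction hypothesis to the quotient.
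\end{proof}

Sets of the form \eqref{form} are closed and are parametrized by $2m$ vectors. Hence \emph{a first-order formula may quantify over all closed subgroups of $\bU(\Q_p)$}.

\begin{Prop}\label{local}
Let $\Gamma$ be a matrix group, and let $M$ be the normal closure in $\Gamma$ of a given finite subset of $\Lambda$. Then $\overline M$ is computable and every $M_p$ is definable. Moreover, one can compute a basis of $\cA$, a finitely generated Zariski-dense subgroup $B\le M$ and a finite set of primes $S_0$, such that for every finite $S\supseteq S_0$:
\begin{enumerate}[$(1)$]
\item the ring $\Z_S[\Gamma]\subseteq\cA$ is the $\Z_S$-span of the basis;
\item $M_p=B_p$ for all $p\notin S$;
\item $M=\{x\in\overline M\cap\Z_S[\Gamma]\mid x\in M_p\text{ for all }p\in S\}$.
\end{enumerate}
\end{Prop}

\begin{proof}
The Lie algebra of $\overline M$ is the smallest $\Gamma$-invariant Lie subalgebra of $\cJ$ containing the logarithms of the given elements. The group $M_p$ is the smallest closed subgroup of $\overline M(\Q_p)$ which contains these elements and is normalized by the generators of $\Gamma$. It is definable by Lemma \ref{closed}.

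Choose a basis of $\cA$ which consists of elements of $\Gamma$ and contains $1$. Let $S_0$ contain the primes in the denominators of left multiplication by the generators and their inverses. This gives (1). By enumeration we find $\mu_1,\dots,\mu_f\in M$ and rational polynomials $P_j$ on $\cA$ with
$$x=\mu_1^{P_1(x)}\cdots\mu_f^{P_f(x)}\qquad\text{for all }x\in\overline M .$$
They exist, because we can take a Mal'cev basis of a finitely generated Zariski-dense subgroup. Put $B=\langle\mu_1,\dots,\mu_f\rangle$, and add the primes in the denominators of the $P_j$ to $S_0$. Then $\overline M\cap\Z_S[\Gamma]\subseteq B_p$ for $p\notin S$, which implies (2).

Let $x$ belong to the right-hand side of (3). As $B_p$ is open in $M_p$, we have $M_p=MB_p$. So there is a finitely generated group $B\le B'\le M$ with $x\in B'_p$ for all $p\in S$, and hence for all primes $p$. The Mal'cev coordinates of $x$ with respect to $B'$ are rational and lie in every $\Z_p$. Therefore $x\in B'\le M$. The other inclusion is clear.
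\end{proof}

We record the following consequence, which is essentially the theorem of Kopytov \cite{kopy68}.

\begin{Cor}\label{member}
Membership in a matrix group $\Gamma$ is decidable, and $\Gamma/\Gamma(\ell)$ is computable for every $\ell$.
\end{Cor}

\begin{proof}
Given a matrix $x$, test whether $x\in\cA$ and whether its image lies in $\Phi$. If so, find $\gamma\in\Gamma$ with the same image and apply (3) with $M=\Lambda$ to $\gamma^{-1}x$.

The group $\Gamma(\ell)$ is the common kernel of all morphisms from $\Gamma$ to the symmetric group $S_\ell$. An assignment $\gamma_j\mapsto s_j$ on the generators defines a morphism if and only if the matrix group generated by the pairs $(\gamma_j,s_j)$ contains no element $(1,s)$ with $s\neq1$. So these morphisms can be listed.
\end{proof}

\section{Rational points on cosets of algebraic groups}\label{sec:cosets}

This section does not involve solvable groups. Its goal is the following theorem.

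\begin{Thm}\label{cosets}
There is an algorithm whose input consists of
\begin{itemize}
\item a $\Q$-group $\bG\le\GL(d,\C)$, and a $\Q$-closed subset $\bV\subseteq\GL(d,\C)$ which is empty or a left coset of $\bG$;
\item a finite set $S$ of primes and, for each $p\in S$, a definable set $V_p\subseteq\bV(\Q_p)$ which is empty or a left coset of an open subgroup of $\bG(\Q_p)$,
\end{itemize}
and which decides whether some $a\in\bV\cap\GL(d,\Z_S)$ lies in $V_p$ for all $p\in S$.
\end{Thm}

When the $V_p$ are compact, this is a consequence of (A2). We reduce to that case by computing a bound for the denominators of a solution. The method is related to Kneser's neighbour method for lattices in a genus.

For $g\in\GL(d,\Q_p)$, let $p^{|g|}$ be the largest absolute value of an entry of $g$ or $g^{-1}$. Then $|g|$ is a non-negative integer and $|gg'|\le|g|+|g'|$. Let $\Omega_r$ be the compact open set of all $(g_p)\in\GL(d,\Q_S)$ with $|g_p|\le r$ for every $p\in S$. Generation by a compact set is not a first-order condition, so we prove a stronger property which is.

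\begin{Lem}\label{descent}
Let $\bU=U(\bG)$, and let $O\le\bG(\Q_p)$ be an open subgroup containing $\bU(\Q_p)$. There is an integer $s$ such that every $g\in O$ with $|g|>s$ can be written as
$$g=c\,g'c'u,\qquad c,g',c'\in O,\quad u\in\bU(\Q_p),\quad |c|,|c'|\le s,\quad |g'|<|g|.$$
\end{Lem}

\begin{proof}
Below, $\kappa$ denotes a sufficiently large constant which does not depend on $g$. Fix a Levi subgroup $L$ and write $g=lu$, with $l\in O_L=O\cap L(\Q_p)$ and $u\in\bU(\Q_p)$. There is a $\bG$-invariant flag on whose factors $\bU$ acts trivially, and it has an $L$-invariant splitting. For this splitting, $l^{\pm1}$ is the block diagonal part of $g^{\pm1}$. So $|l|-|g|$ is bounded above.

Write $L(\Q_p)=CYC$ as in (L3), and take a compact open subgroup $K\le O_L$. Cover $C$ by finitely many cosets $Ka_i$, and also by finitely many cosets $b_jK$. Then $O_L$ is the union of the sets $K(O_L\cap a_iYb_j)K$. If $O_L\cap a_iYb_j$ is non-empty, it is a single right coset of $Y_i=O_L\cap a_iYa_i^{-1}$. Hence $l=kyk'$, where $y\in Y_i$ for some $i$, the elements $k,k'\in O$ satisfy $|k|,|k'|\le\kappa$, and $|y|\le|g|+\kappa$.

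The group $Y_i$ is free abelian of finite rank and simultaneously diagonalizable, with powers of $p$ as eigenvalues. The largest absolute value $\nu(y)$ of the exponents of these powers extends to a norm on $Y_i\otimes\R$, and it differs from $|y|$ by at most $\kappa$. Given $b>0$, choose a lattice point $y_0$ near the point at distance $\min(b,\nu(y))$ from the origin on the segment to $y$. Then $y=y_0y_1$ in $Y_i$ with
$$\nu(y_0)\le b+\kappa,\qquad\nu(y_1)\le\max(\nu(y)-b,0)+\kappa .$$
Take $b=5\kappa$, $c=ky_0$, $g'=y_1$ and $c'=k'$. Then $|c|\le8\kappa$ and $|g'|\le\max(|g|-\kappa,2\kappa)$. So any $s\ge8\kappa$ works.
\end{proof}

\begin{Prop}\label{cocompact}
Let $O=\prod_{p\in S}O_p$, where each $O_p$ is a definable open subgroup of $\bG(\Q_p)$ containing $\bU(\Q_p)$, and put $\Delta=\bG(\Z_S)\cap O$. One can compute an integer $r$ with $O=\Delta\,(O\cap\Omega_r)$.
\end{Prop}

\begin{proof}
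The group $\bU(\Q_p)$ is definable, since $\bU$ consists of the $u\in\bG$ with $\operatorname{tr}((u-1)g)=0$ for all $g\in\bG$. So for a given $s$ the conclusion of Lemma \ref{descent} is a first-order sentence, and by (A1) we find an $s$ for which it holds for all $O_p$. Induction on $|g|$ shows that $O$ is generated by $O\cap\Omega_s$ and $\bU(\Q_S)$.

Next we search for an integer $r\ge0$ and a finite set $E\subseteq\Delta$ with
\begin{equation}\label{step}
O\cap\Omega_{r+s}\subseteq E\,(O\cap\Omega_r).
\end{equation}
These exist. Indeed, by (L1) the set $\Delta\backslash O/(O\cap\Omega_0)$ is finite, so $O=\Delta(O\cap\Omega_r)$ for large $r$, and compactness gives $E$. Condition \eqref{step} is decidable. For each $p$ we determine by (A1) which subsets of $E$ have the form $\{e\in E\mid|e^{-1}g|\le r\}$ with $g\in O_p$ and $|g|\le r+s$. We then check that any choice of one such subset for each $p$ has a common element.

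By \eqref{step}, the set $W=\Delta(O\cap\Omega_r)$ is stable under right multiplication by $O\cap\Omega_s$. Let $c\in O\cap\Omega_r$ and $u\in\bU(\Q_S)$. By (L2) there is an $e\in\bU(\Z_S)\le\Delta$ so close to $cuc^{-1}$ that $e^{-1}cu\in c\,(O\cap\Omega_0)$. Hence $W$ is also stable under $\bU(\Q_S)$. Both generating sets are symmetric, and we conclude that $W=O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cosets}]
We can test whether $\bV$ or some $V_p$ is empty, so assume that none of them is. Put $V=\prod_{p\in S}V_p$. If $a\in\bV\cap\GL(d,\Z_S)$ lies in $V\bU(\Q_S)$, then $ae\in V$ for some $e\in\bU(\Z_S)$, by (L2) and because $V$ is open. We may therefore replace each $V_p$ by $V_p\bU(\Q_p)$. Then Proposition \ref{cocompact} applies to the groups $O_p=V_p^{-1}V_p$ and gives an integer $r$.

By (A1) we find $r_0$ such that $V\cap\Omega_{r_0}$ contains some point $v$. If $a$ is a solution, then $a^{-1}v=ec$ with $e\in\Delta$ and $c\in O\cap\Omega_r$. So $ae=vc^{-1}$ is a solution in $\Omega_{r_0+r}$, and it suffices to look for solutions there.

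Again by (A1), we find a principal congruence subgroup $\Sigma\le\GL(d,\Z)$ with $\Sigma\cap\bG\subseteq O$. The set $\GL(d,\Z_S)\cap\Omega_{r_0+r}$ is a finite union of cosets $g\Sigma$. They can be listed by running through the finitely many possibilities for the lattice $g\Z^d$. Two points of $g\Sigma\cap\bV$ differ by an element of $O$, so either all or none of them lie in $V$. If we know that $g\Sigma\cap\bV$ is non-empty, we find a point by enumeration and test it by (A1).

It remains to decide whether $g\Sigma$ meets $\bV$, that is, whether $\gamma\bG=g^{-1}\bV$ for some $\gamma\in\Sigma$. Choose $k$ such that $\bG$ and $g^{-1}\bV$ are both defined in $\GL_d$ by polynomials of degree at most $k$ in the matrix entries. Compute the spaces $W_1$ and $W_2$ of all rational polynomials of degree at most $k$ which vanish on these two sets. The condition becomes $\gamma W_1=W_2$ for the action by left translation. This action preserves the lattice of integral polynomials. So the condition holds if and only if $\dim W_1=\dim W_2$ and $\gamma w_1=\pm w_2$, where $w_i$ is a primitive integral vector spanning the top exterior power of $W_i$. The existence of such a $\gamma$ is decidable by (A2).
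\end{proof}

\section{Isomorphisms between matrix groups}\label{sec:lin}

We now combine the previous sections. The next proposition also keeps track of a normal subgroup, which will be needed for finitely presented groups.

\begin{Prop}\label{match}
Let $\Gamma=\langle\gamma_1,\dots,\gamma_k\rangle$ and $\Gamma'=\langle\gamma_1',\dots,\gamma_k'\rangle$ be matrix groups. Let $M$ and $M'$ be the normal closures in $\Gamma$ and $\Gamma'$ of given finite subsets of $\Lambda$ and $\Lambda'$. It is decidable whether there is an isomorphism $a:\cA\to\cA'$ of the enveloping algebras with
\begin{equation}\label{goal}
a(\Gamma)=\Gamma',\qquad a(M)=M',\qquad a(\gamma_j)\in\gamma_j'\Lambda'\ \text{ for all }j.
\end{equation}
\end{Prop}

\begin{proof}
We may assume that $\cA$ and $\cA'$ have the same dimension $d$. Choose bases and a set $S$ for which Proposition \ref{local} holds for $\Lambda$, $M$, $\Lambda'$ and $M'$. Let $\bV\subseteq\GL(d,\C)$ be the set of algebra isomorphisms $a:\cA\otimes\C\to\cA'\otimes\C$ with
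$$a(\overline\Lambda)=\overline{\Lambda'},\qquad a(\overline M)=\overline{M'},\qquad a(\gamma_j)\in\gamma_j'\overline{\Lambda'}\ \text{ for all }j.$$
For $p\in S$, let $V_p$ be the definable set of all $a\in\bV(\Q_p)$ with
$$a(\Lambda_p)=\Lambda'_p,\qquad a(M_p)=M'_p,\qquad a(\gamma_j)\in\gamma_j'\Lambda'_p\ \text{ for all }j.$$
The same conditions with the unprimed objects on both sides define a $\Q$-group $\bG$ and subgroups $O_p\le\bG(\Q_p)$. The sets $\bV$ and $V_p$ are empty or left cosets of $\bG$ and $O_p$ respectively.

We check that $O_p$ is open. Recall that $\Lambda_p$ and $M_p$ are open in $\overline\Lambda(\Q_p)$ and $\overline M(\Q_p)$. So every $a\in\bG(\Q_p)$ close to the identity satisfies $a(\gamma_j)\in\gamma_j\Lambda_p$ for all $j$, and maps the given normal generators of $M$ into $M_p$. It follows that $a(\gamma)\in\gamma\Lambda_p$ for all $\gamma\in\Gamma$, and in particular $a(\Lambda)\subseteq\Lambda_p$. Since $\Gamma\Lambda_p$ normalizes $M_p$, also $a(M)\subseteq M_p$. Taking closures and applying the same argument to $a^{-1}$, we get $a\in O_p$.

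By Theorem \ref{cosets} it now suffices to show that \eqref{goal} holds if and only if $a\in\bV\cap\GL(d,\Z_S)$ and $a\in V_p$ for all $p\in S$. If \eqref{goal} holds, then $a$ maps $\Lambda$ onto $\Lambda'$ and $\Z_S[\Gamma]$ onto $\Z_S[\Gamma']$, which gives these conditions. Conversely, under these conditions Proposition \ref{local}(3) gives $a(\Lambda)=\Lambda'$, $a(M)=M'$ and $\gamma_j'^{-1}a(\gamma_j)\in\Lambda'$. Hence also $a(\Gamma)=\Gamma'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainlin}]
By restriction of scalars we may assume that $\Gamma_1,\Gamma_2\le\GL(n,\Q)$. Choose an odd prime $q$ which divides no denominator of a generator or its inverse. Reduction modulo $q$ has a torsion-free kernel, so both groups $\Gamma_i(\ell)$ are torsion-free for $\ell=|\GL(n,\Z/q\Z)|$.

By Proposition \ref{exist} and Corollary \ref{member} we can compute the sum of $\hat\rho_i$ and the regular representation of $\Gamma_i/\Gamma_i(\ell)$. This sum is faithful, since the kernel of $\hat\rho_i$ is torsion. We replace $\Gamma_i$ by its image. By Theorem \ref{affine}, every isomorphism $\varphi:\Gamma_1\to\Gamma_2$ is now conjugation by a rational linear map. So it extends to an isomorphism $\cA_1\to\cA_2$, and the induced isomorphism $\Phi_1\to\Phi_2$ extends to $\cA_1/\cJ_1\to\cA_2/\cJ_2$. After composing $\varphi$ with an inner automorphism, the induced map is a member $\theta$ of the list of Lemma \ref{list}.

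For each $\theta$ in the list, enlarge the two generating sets to tuples of equal length whose images correspond under $\theta$. Apply Proposition \ref{match} to these tuples, with $M$ and $M'$ trivial. The groups are isomorphic if and only if the answer is positive for some $\theta$.
\end{proof}

\section{Generalization to finitely presented groups}\label{sec:fp}

For groups given by presentations there are two further difficulties. To apply Proposition \ref{exist} we have to recognize a representation with torsion kernel. Moreover, no representation over $\Q$ detects the subgroup $R$ of Theorem \ref{structure}. We deal with the first difficulty by showing that finitely many relations control the Hirsch length.

\begin{Prop}\label{relators}
Given a matrix group $\Gamma=\langle\gamma_1,\dots,\gamma_k\rangle$, one can compute a finite set $\cR$ of relators of $\Gamma$ such that every matrix group $\Gamma'=\langle\gamma_1',\dots,\gamma_k'\rangle$ satisfying $\cR$ has $h(\Gamma')\le h(\Gamma)$.
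\end{Prop}

\begin{proof}
Take $S$ as in Proposition \ref{local} for $M=\Lambda$. We say that $t\in\Gamma$ \textbf{contracts} $w\in\overline\Lambda(\Q_p)$ if $t^iwt^{-i}\to1$ as $i\to\infty$. Equivalently, $\log w$ is annihilated by $f(\Ad t)$ for some monic polynomial $f$ of degree $\dim\cA$ whose other coefficients lie in $p\Z_p$. Contracted elements belong to the open subgroup $\Lambda_p$. Let $D$ be the subgroup generated by all of them, for all $t\in\Gamma$.

\emph{Step 1: $\Lambda_p$ is compact modulo the closure of $D$.} The group $D$ is generated by subgroups $\exp(\Q_pv)$, so by Lemma \ref{closed} its closure has the form $\exp(\fd)$. It is normalized by $\Gamma$, so $\fd$ is an ideal in the Lie algebra of $\overline\Lambda(\Q_p)$. On the quotient by $\fd$, all eigenvalues of elements of $\Gamma$ have absolute value $1$. Since $\Gamma$ is finitely generated and virtually triangularizable over a finite extension of $\Q_p$, it acts on this quotient through a bounded group. The conjugates of finitely many normal generators of $\Lambda$ thus form a bounded subset of $\overline\Lambda(\Q_p)/\exp(\fd)$. In a unipotent $p$-adic group a bounded set generates a bounded subgroup, which proves the claim.

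\emph{Step 2: the set $\cR$.} Consider finitely generated subgroups $A\le B\le\Lambda$, a finite set $T\subseteq\Gamma$ containing the $\gamma_j$, and an integer $m$. We require that $A$ contains the subgroup from Proposition \ref{local}, so that $A_p=\Lambda_p$ for $p\notin S$. We also require that the words chosen as generators of $A$ include the defining relators of $\Phi$. Call $w$ \textbf{absorbed} if some $t\in T$ contracts $w$ and $t^iwt^{-i}\in B_p$ for all $i\ge0$. We impose the following condition.
\begin{itemize}
\item[$(*)$] For all $p\in S$, all $j$ and all generators $x$ of $A$, the element $\gamma_jx\gamma_j^{-1}$ is the product of an element of $A_p$ and $m$ absorbed elements.
\end{itemize}
This condition is decidable by Lemma \ref{closed} and (A1). Indeed, the forward orbit of $w$ lies in $B_p$ if and only if $w$ lies in a closed subgroup of $B_p$ which $t$ conjugates into itself.

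The condition can also be met. By Step 1 we can choose $A$ with $\Lambda_p=A_pD$ for each $p\in S$. Then $(*)$ involves finitely many contracted elements. Their forward orbits are bounded, so they lie in $B_p$ for large $B$. We therefore find $A$, $B$, $T$ and $m$ by enumeration.

Extend the generating words of $A$ to generating words $x$ of $B$, and fix words for the elements of $T$. Let $C\le\Lambda$ be generated by the words $x$ and $txt^{-1}$ with $t\in T$. We take for $\cR$ the relators of a finite presentation of $C$ on these generators, written in the $\gamma_j$.

\emph{Step 3: the estimate.} Suppose that $\Gamma'$ satisfies $\cR$, and write $t'$ for the value in $\Gamma'$ of the word $t$. Evaluating words gives a morphism $\eta:C\to\Gamma'$ with $\eta(txt^{-1})=t'\eta(x)t'^{-1}$ for $x\in B$ and $t\in T$. By the proof of Proposition \ref{exist} we may assume that $H=\overline{\Gamma'}$ satisfies $\dim U(H)=h(\Gamma')$. Let $H_0$ be the identity component of $\overline{\eta(C)}$. Both $B$ and $\gamma_jB\gamma_j^{-1}$ have finite index in $C$, so $H_0$ is normal in $H$.

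The image of $C$ in $H/H_0$ is finite and nilpotent. Let $\eta_p$ be the resulting morphism from $C$ to its Sylow $p$-subgroup. It extends continuously to $C_p$, and it satisfies $\eta_p(txt^{-1})=t'\eta_p(x)t'^{-1}$ for $x\in B_p$ and $t\in T$. If $w$ is absorbed, then $\eta_p(w)$ is conjugate to $\eta_p(t^iwt^{-i})$ for every $i\ge0$, so $\eta_p(w)=1$. Hence each $\gamma_j'$ normalizes $\eta_p(A)$. This follows from $(*)$ for $p\in S$, and from $A_p=\Lambda_p$ for $p\notin S$.

So the image of $A$ is a finite normal subgroup of the image of $\Gamma'$ in $H/H_0$. The quotient satisfies the defining relators of $\Phi$. By Lemma \ref{inequality},
$$h(\Gamma')=\dim U(H_0)+\dim U(H/H_0)\le h(C)+h(\Phi)=h(\Gamma).\qedhere$$
\end{proof}

\begin{Cor}\label{compute}
From a finite presentation of a virtually solvable group $\Gamma$ of finite rank, one can compute a translation-like action of $\Gamma$.
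\end{Cor}

\begin{proof}
Enumerate the representations $\sigma$ of $\Gamma$ over $\Q$ and compute the set $\cR$ for each image. In parallel, search for a proof that $\cR$ lies in a finite normal subgroup $Z$ of $\Gamma$. Such a proof consists of finitely many equalities in $\Gamma$. The search succeeds when $\ker\sigma=R$, since every finite subset of $R$ lies in a finite characteristic subgroup of $R$.

Whenever the search succeeds, the largest residually finite quotient of $\Gamma/Z$ is a matrix group of Hirsch length $h(\Gamma)$ which satisfies $\cR$. So $h(\Gamma)\le h(\sigma(\Gamma))$, the kernel of $\sigma$ is torsion, and Proposition \ref{exist} applies.
\end{proof}

For $\ell\ge1$, let $\Phi_\ell(\Gamma)$ be the image of $\Gamma$ under the sum of the holonomy and the regular representation of $\Gamma/\Gamma(\ell)$. It is a completely reducible matrix group. The next lemma addresses the second difficulty.

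\begin{Lem}\label{lift}
Let $\Gamma$ be a finitely generated virtually solvable group of finite rank, and let $\ell$ be sufficiently large. Let $\varepsilon:F\to\Gamma$ be any epimorphism from a finitely generated free group, and $\pi:F\to\Phi_\ell(\Gamma)$ the induced map. Then $F$ has a representation $\eta$ over $\Q$ such that $\ker\eta\le\ker\varepsilon$ and $\eta(\ker\pi)$ is unipotent.
\end{Lem}

\begin{proof}
Take $\psi:\Gamma^*\to\Gamma$ as in Theorem \ref{cover} and a torsion-free normal subgroup $\Gamma_0^*\le\Gamma^*$ of finite index. Let $\ell$ be so large that $\Gamma(\ell)\le\psi(\Gamma_0^*)$ and that $\Gamma(\ell)/R$ is torsion-free.

We claim that the kernel $K$ of $\Gamma\to\Phi_\ell(\Gamma)$ lies in $P=\Fitt(\Gamma)$. The group $K$ acts by translations, and $K\cap\ker\rho$ is a torsion subgroup of $\Gamma(\ell)$, so it lies in $R$. Hence $KR/R$ is nilpotent. The group $\Gamma/[P,P]$ is virtually metabelian and thus residually finite, so $R\le[P,P]$. It follows that $KP/[P,P]$ is a product of two nilpotent normal subgroups and is nilpotent. By Hall's theorem $KP$ is nilpotent, which proves the claim.

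The normal subgroup $F_0=\varepsilon^{-1}(\psi(\Gamma_0^*))$ is free, has finite index in $F$ and contains $\ker\pi$. Lift $\varepsilon|_{F_0}$ to a morphism $\varepsilon^*:F_0\to\Gamma_0^*$. By the claim, $\varepsilon^*(\ker\pi)$ lies in the nilpotent normal subgroup $\psi^{-1}(P)\cap\Gamma_0^*$. By Theorem \ref{structure} and Proposition \ref{exist}, the group $\Gamma_0^*$ has a faithful representation $\hat\rho^*$ in which this subgroup is unipotent. The representation $\eta$ of $F$ induced from $\hat\rho^*\circ\varepsilon^*$ has both required properties, because $\ker\pi$ is normal in $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainfp}]
If the finitely presented groups $\Gamma_1$ and $\Gamma_2$ are isomorphic, an isomorphism is found by enumeration. It therefore suffices to give a second procedure which halts exactly when they are not isomorphic.

\emph{The tests.} By Corollary \ref{compute} we can compute the groups $\Phi_\ell(\Gamma_i)$ for every $\ell$. Let $\Theta_\ell$ be the list of isomorphisms $\Phi_\ell(\Gamma_1)\to\Phi_\ell(\Gamma_2)$ from Lemma \ref{list}. Fix $\theta\in\Theta_\ell$ and use it to identify both groups with one group $\Phi$.

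Let $X_i$ be the generating set of $\Gamma_i$, let $F$ be the free group on $X_1\sqcup X_2$, and let $\pi:F\to\Phi$ be the natural map. Define $\varepsilon_i:F\to\Gamma_i$ as the identity on $X_i$, sending each other letter to a word in $X_i$ with the same image in $\Phi$. Then $\ker\varepsilon_i\le\ker\pi$, and $\ker\varepsilon_i$ is the normal closure of a known finite set.

Let $\sigma$ be a representation of $\Phi$ over $\Q$ and let $c\ge1$. Write $J$ for the kernel of $\sigma\circ\pi$ on the group algebra $\Q F$, and put $\cA=\Q F/J^c$. From a basis of $\Q F/J$ we obtain finitely many generators of $J$ as a right ideal, and their products of length $c$ generate $J^c$ as a right ideal. So $\cA$ is a finite-dimensional algebra with a known finite presentation, and its multiplication table is found by enumeration.

The image $\widetilde\Gamma$ of $F$ in $\cA$ is a matrix group with enveloping algebra $\cA$. Its unipotent part $\widetilde\Lambda$ contains the image of $\ker\pi$, and hence the images $M_i$ of $\ker\varepsilon_i$. We say that $\theta$ \textbf{passes the test} $(\sigma,c)$ if $\cA$ has an automorphism $a$ with
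$$a(\widetilde\Gamma)=\widetilde\Gamma,\qquad a(M_1)=M_2,\qquad a(x)\in x\widetilde\Lambda\ \text{ for all }x\in X_1\sqcup X_2 .$$
This is decidable by Proposition \ref{match}. Our procedure searches for an $\ell$ such that every $\theta\in\Theta_\ell$ fails some test, and halts when it has found one.

\emph{Isomorphic groups.} Suppose that $\varphi:\Gamma_1\to\Gamma_2$ is an isomorphism, and fix $\ell$. By Theorem \ref{affine}, $\varphi$ induces an isomorphism $\Phi_\ell(\Gamma_1)\to\Phi_\ell(\Gamma_2)$ which is conjugation by a linear map. After composing with an inner automorphism, we may assume that this induced map is some $\theta\in\Theta_\ell$.

We lift $\varphi$ to $F$ by the classical argument of Tietze. Let $\varepsilon:F\to\Gamma_2$ agree with $\varphi\varepsilon_1$ on $X_1$ and with $\varepsilon_2$ on $X_2$. Multiplying the letters of $X_2$ by suitable words in $X_1$ gives $\beta_1\in\Aut(F)$ with $\varphi\varepsilon_1\beta_1=\varepsilon$. Symmetrically, there is a $\beta_2\in\Aut(F)$ with $\varepsilon_2\beta_2=\varepsilon$. Then $\beta=\beta_2\beta_1^{-1}$ satisfies $\varepsilon_2\beta=\varphi\varepsilon_1$. Hence $\beta(\ker\varepsilon_1)=\ker\varepsilon_2$ and $\pi\beta=\pi$. In particular $\beta$ preserves every ideal $J^c$, and the induced automorphism of $\cA$ shows that $\theta$ passes every test. So the procedure does not halt.

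\emph{Non-isomorphic groups.} Suppose that $\Gamma_1\not\cong\Gamma_2$. Choose $\ell$ for which Lemma \ref{lift} holds for both groups, and let $\theta\in\Theta_\ell$. Let $\eta$ be the sum of the representations which the lemma gives for $\varepsilon_1$ and $\varepsilon_2$. The normal subgroup $\ker\pi$ acts unipotently, and therefore trivially on every composition factor of $\eta$. So the sum $\sigma$ of these factors is a representation of $\Phi$.

If $c$ is the number of factors, then $\eta$ vanishes on $J^c$ and thus factors through $\widetilde\Gamma$. Since $\ker\eta\le\ker\varepsilon_i$, both maps $\varepsilon_i$ factor through $\widetilde\Gamma$ as well. Hence $\widetilde\Gamma/M_i\cong\Gamma_i$. These two quotients are not isomorphic, so $\theta$ fails the test $(\sigma,c)$. This holds for every member of the finite list $\Theta_\ell$, and the procedure halts.
\end{proof}

\end{document}
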